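\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corr}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}
\title{\bf Tsen's Theorem for Stein Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the field of meromorphic functions on a connected Stein manifold of dimension two is $C_2$: over this field every form of degree $d$ in more than $d^2$ variables has a nontrivial zero. The bound is sharp, and the form may be singular. The proof combines rationally connected fibrations with Oka theory.
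\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

A field is called $C_i$ if every form of degree $d$ over it in more than $d^i$ variables has a nontrivial zero. By the theorem of Tsen and Lang [L], the function field of an $n$--dimensional complex variety is $C_n$. It is natural to ask whether the same is true of the field $\cM(S)$ of meromorphic functions on a connected Stein manifold $S$ of dimension $n$. The classical proof compares the number of unknown coefficients with the number of equations, and for holomorphic functions both are infinite.

Some of the expected consequences are known. M.~Artin showed that $\cM(S)$ has trivial Brauer group when $n=1$, see [Gu]. For $n=2$, Benoist [B] proved that $\cM(S)$ has cohomological dimension 2, that period equals index, and that Serre's Conjecture II holds. These theorems concern special varieties, mainly homogeneous ones, and do not apply to a general form of degree at least 3. To our knowledge the $C_2$ property has been open for every Stein surface. Its local version, for power series in two variables, is a well known problem, see [COP]; diagonal forms were treated in [CDLR].

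Here we answer the question for $n=2$. We first replace the hypersurface by a rationally connected fibration over $S$, which degenerates along a curve $\Delta$. Off $\Delta$ the Oka principle of Du, Guo, and Xie [DGX] is available, so the real task is to find a section near $\Delta$. This curve may have infinitely many components and singular points, and solutions chosen independently at these points need not fit together. We therefore attach to each component of $\Delta$ one variety of jets that serves all points of the component at once. These varieties come from Tsen's count on algebraic surfaces, through an infinite sequence of degenerations. Jets of this kind can be glued along $\Delta$ by means of rational curves, and then corrected to an actual section.

Section 1 contains the statements and the results we quote. The algebraic construction is in Section 2 and the local theory in Section 3. In Section 4 we work along $\Delta$, and in Section 5 on all of $S$.

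\section{Background and results}

\noindent
{\bf 1.1.\ Forms over fields of meromorphic functions}.

\begin{thm}
If $S$ is a connected Stein manifold of dimension 2, then $\cM(S)$ is a $C_2$ field.
\end{thm}

For instance, a form of degree $d$ in $d^2+1$ variables whose coefficients are entire functions on $\bC^2$ has a nontrivial zero in entire functions. One cannot do with $d^2$ variables: if $x,y\in\cO(S)$ are local coordinates centered at some point, comparison of lowest terms shows that $\sum_{0\le i,j<d}x^iy^ju_{ij}^d$ has no nontrivial zero.

The $C_2$ property passes to finite extensions [L] and to increasing unions. Hence:

\begin{corr}
The following fields are $C_2$: the field of meromorphic functions on an irreducible complex space that is finite over a connected two dimensional Stein manifold and surjects on it; the field of meromorphic germs along a connected Stein compact set in a complex surface; the field of complex valued meromorphic functions on a compact connected real analytic surface.
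\end{corr}

We do not treat arbitrary singular Stein surfaces, or dimensions above 2.

\medskip\noindent
{\bf 1.2.\ Rational connectivity}.
All fields have characteristic 0. A variety is called rationally connected if it is geometrically integral and a smooth projective model of it is rationally connected. This is a constructible condition in families, and over $\bC$ such a model is simply connected [K1]. We need three further facts.

(R1) A variety that is fibered over a rationally connected base with rationally connected generic fiber is rationally connected. A projective fibration over a curve with rationally connected generic fiber, over an algebraically closed field, has a section through finitely many given points in distinct smooth fibers [GHS, KMM]. On a rationally connected variety over $\bC((x))$ the rational points are dense [CT, Th\'eor\`eme 7.5].

(R2) Over a large field, such as a nontrivially valued henselian field, every rational point of a smooth projective rationally connected variety lies on a very free rational curve defined over that field [K2].

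(R3) If a foliation on a smooth projective variety is regular along a complete curve and ample on it, then the leaf through a general point of the curve is algebraic and rationally connected [BM, KST].

\medskip\noindent
{\bf 1.3.\ Oka theory}.
We use Cartan's theorems, Oka--Weil approximation, and the following.

(O1) A surjective proper holomorphic submersion with projective rationally connected fibers is an Oka map [DGX]. In particular, if $X$ is a Stein manifold mapping holomorphically to the base, then a continuous lift that is holomorphic near a compact $\cO(X)$--convex set can be approximated on this set by holomorphic lifts.

(O2) Let $(A,B)$ be a Cartan pair: $A,B,A\cap B,A\cup B$ are Stein compact sets, and $\overline{A\setminus B}\cap\overline{B\setminus A}=\emptyset$. Let $\sigma(z,\zeta)$ be a holomorphic family of sections of a submersion near $A\cap B$, with $\zeta$ in a ball, submersive in $\zeta$ at $0$. If $\tilde\sigma$ is a family close to $\sigma$, there are holomorphic maps $\alpha$ near $A$ and $\beta$ near $B$ such that $\sigma(z,\alpha(z))=\tilde\sigma(z,\beta(z))$ near $A\cap B$. They tend to $0$ as $\tilde\sigma\to\sigma$. See [F2, Sections 5.7--5.9].

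\section{Rationally connected families of solutions}

In this section we extract rationally connected varieties from Tsen's count. The idea that lifts of curves should lie in a rationally connected subfamily is due to Graber, Harris, Mazur, and Starr [GHMS]. We need a version with bounds.

Fix a complex curve $C$ of genus 2. Let $B$ be a finite product of projective spaces, whose factors carry weights $a_\nu>0$, and let $\cV\subset B\times\bP^N$ be closed. A lift of $\varphi\colon C\to B$ is a map $(\varphi,u)\colon C\to\cV$; its height is $\deg u$. We say that $\cV$ has {\it property $(k,H)$} if every $\varphi$ with $\deg\varphi_\nu\le a_\nu k$ has a lift of height $\le H$.

For large $k$ it suffices to check this for general maps of degrees $\lfloor a_\nu k\rfloor$. Indeed, they are dense in the irreducible variety $\mathcal Q$ of tuples of sections of line bundles of these degrees, taken up to a scalar in each factor. A map of lower degree gives a point of $\mathcal Q$ if we multiply its coordinates by sections. Lifts specialize, and their heights do not increase.

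\begin{lemma}
Given $B,a_\nu,N$, and $0<\eta<1/2$, there are $k_0$ and $D$ as follows. If $k\ge k_0$, $H\le2k$, and $\cV$ has property $(k,H)$, then $\cV$ contains an irreducible $Y$ of degree $\le D$, with rationally connected generic fiber over $B$, that has property $(k',H)$ for some $k'\ge(1-\eta)k$. Moreover, the lifts of height $\le H$ of general maps of degrees $\lfloor a_\nu k'\rfloor$ sweep out $Y$.
\end{lemma}

\begin{proof}
Let $n_0=\dim B+N$ and $\epsilon=\eta\min a_\nu/(4n_0^2)$. Choose an irreducible family of lifts that dominates $\mathcal Q$. Let $Y$ be the variety it sweeps out, $\tilde Y$ a resolution, $f\colon C\to\tilde Y$ a general member, and $E=f^*T\tilde Y$.

Suppose the last Harder--Narasimhan quotient of $E$ has slope $<\epsilon k$. Fix the values of $f$ at $q=\lceil\epsilon k\rceil$ points of $C$. Sections of $E$ that vanish at these points map to zero in that quotient. So by generic smoothness the resulting subfamily sweeps out a proper subvariety $Y'\subset Y$. Its image in $\mathcal Q$ has codimension $\le qn_0$, and so has a nonempty fiber of this image over the space of line bundles. Let $\varphi$ be any map of degrees $\le\lfloor a_\nu k\rfloor-qn_0-2$. Its multiples by sections form, in this fiber of $\mathcal Q$, a product of linear spaces of dimension $\ge qn_0$ each. Hence they meet the closure of the image, and $\varphi$ lifts to $Y'$ with height $\le H$. We start again with $Y'$, keeping $\epsilon$. This happens at most $n_0$ times, and altogether $k$ drops by at most $\eta k$. Thus we may assume that all quotients of $E$ have slope $\ge\epsilon k$. In particular $H^1(E)=0$.

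As the family dominates $\mathcal Q$, the map $H^0(E)\to H^0(\varphi^*TB)$ is onto. Since $\varphi^*TB$ is globally generated, $E\to\varphi^*TB$ is onto, and its kernel has $H^1=0$. By Riemann--Roch in genus 2, all quotients of the kernel have positive degree, so it is ample. By (R3) the components of a general fiber of $\tilde Y\to B$ are rationally connected.

Let $B'\to B$ be the Stein factorization and fix $c_0\ne c_1\in C$. The triples $(\varphi,b_0,b_1)$, with $b_i\in B'$ a general point above $\varphi(c_i)$, form an irreducible variety, generically finite over $\mathcal Q$. Our family must dominate it. But a lift of $\varphi$ to $B'$ is determined by $b_0$. Hence $b_0$ determines $b_1$, and $B'=B$.

Finally we bound the degree. Let $\mathcal H$ be the Segre polarization, so that $\deg f^*\mathcal H\le Ak$ with $A$ independent of $k$. Take a line bundle $\mathcal A$ of degree $lk$ on $C$, and filter $H^0(C\times\tilde Y,\mathcal A\boxtimes\mathcal H^l)$ by the order of vanishing along the graph of $f$. The $j$'th quotient embeds in the sections of $\mathcal A\otimes f^*\mathcal H^l\otimes\operatorname{Sym}^jE^*$, and there are none for $j>J=\lfloor(1+A)l/\epsilon\rfloor$. Therefore
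$$
(lk-1)\,h^0(\tilde Y,\mathcal H^l)\le\bigl((1+A)lk+1\bigr)\binom{J+\dim Y}{\dim Y}.
$$
Letting $l\to\infty$ bounds $\deg Y$.
\end{proof}

We shall apply the lemma to spaces of rational functions of a variable $y$. Let $\Pi_n=\bP^{2n+1}$ be the space of pairs $(P:Q)$ of polynomials of degree $\le n$, standing for $P/Q$. Let $U_e$ be the projective space of vectors of polynomials of degree $\le e$; the length of the vectors will be clear from the context. A function or a vector on $C\times\bP^1$ has bidegree $\le(k,n)$ if it is given by a map of degree $\le k$ from $C$ to $\Pi_n$ or $U_n$.

Let $X\subset\bA^p\times\bP^N$ be closed. We say that $X$ {\it lifts $(k,e)$ with constant $a$} if for every $p$--tuple $T$ of functions of bidegree $\le(ak,ae)$ there is a vector $u$ of bidegree $\le(k,e)$ with $(T,u)\in X$.

\medskip\noindent
{\it Markings}. Suppose we are given a countable, possibly empty, list of triples $(f_i,c_i,b_i)$. Here $f_i$ is an irreducible polynomial in finitely many variables, $c_i$ is a positive integer, and $b_i(s)(t)$ is a $p$--tuple of polynomials in $t$ of degree $<c_i$. The coefficients of $b_i$ are regular functions of $s$ on a dense open subset $J_i$ of the hypersurface $f_i=0$.

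We introduce variables that stand for rational functions of $y$: a $p$--tuple $\sigma$ and, for each $i$, a tuple $s_i$ and a single variable $w_i$. A {\it root of type $i$} is a simple zero $y_0\ne0,\infty$ of $f_i(s_i(y))$ with $s_i(y_0)\in J_i$. Near it we use the coordinate $t=y/y_0-1$. Put $\theta=y\,\partial/\partial y$. There is a tuple $\beta_i$ of rational expressions in $s_i,\theta s_i,\theta^2s_i,\ldots$ such that, after shrinking $J_i$,
$$
\beta_i\equiv b_i(s_i(y_0))(t)\pmod{t^{c_i}}\qquad\text{at every root of type }i.
$$
To find it, write $\beta_i=\sum_{j<c_i}g_jf_i(s_i)^j$ and solve for the $g_j$ one after the other; this requires division by $\theta f_i(s_i)$ only. At {\it level $\ell$} we use $\sigma$ and the variables with $i\le\ell$, and put
\begin{equation}
V_\ell=1+\sum_{i\le\ell}\frac{w_i}{f_i(s_i)^{c_i}},\qquad
W_\ell=\sum_{i\le\ell}\frac{w_i\beta_i}{f_i(s_i)^{c_i}},\qquad
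T_\ell=\frac{\sigma+W_\ell}{V_\ell}.
\end{equation}
For general values of the variables, $T_\ell\equiv\beta_i\bmod t^{c_i}$ at each root of type $i$.

Index the scalar variables other than those of $\sigma$ by $\nu$. There are constants $\gamma_\nu$, independent of $\ell$, such that the bidegrees of $V_\ell$ and of any entry of $W_\ell$ add up to at most $\sum\gamma_\nu\operatorname{bideg}(\nu)$. Give the entries of $\sigma$ a weight $a_0\le a/2$, and the other variables weights $a_\nu$ with $\sum\gamma_\nu a_\nu\le a_0/2$. We take all weights to be reciprocals of integers. Choose $e_1<e_2<\ldots$, each dividing the next, so that $a_\nu e_\ell$ is an integer $\ge2$ for all variables of level $\ell$, including $\nu=0$. For the empty list take $e_{\ell+1}=2e_\ell$. Let
$$
B_\ell=\prod\Pi_{a_\nu e_\ell-1},
$$
with one factor for each scalar variable of level $\ell$.

Let $Y\subset B_\ell\times U_{e_\ell}$ be irreducible, with geometrically irreducible generic fiber over $B_\ell$. Write $Z(Y)$ for the closure of the set of points $(T_\ell(y),u(y))$, where $(\varphi,u)\in Y$ and $y$ are general. For $i\le\ell$ let $Y^i$ consist of the triples $(\varphi,u,y_0)$, with $(\varphi,u)\in Y$ and $y_0$ a root of type $i$. It is \'etale over $Y$. Since $s_i(y_0)=s$ is a linear condition on $\varphi$, the variety $Y^i$ is irreducible, with geometrically irreducible generic fiber over $J_i$. Let $r_i(Y)$ be the order of vanishing of $u$ at $y_0$ at its generic point. Let
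$$
G_i(Y)\subset J_i\times\bP^N(\bC[t]/t^{c_i})
$$
be the closure of the set of pairs $(s_i(y_0),\,[u/t^{r_i}]\bmod t^{c_i})$, for general triples.

For $Y'$ of level $\ell$ and $Y$ of level $\ell+1$, write $Y'\preceq Y$ if $Z(Y')\subset Z(Y)$ and, for each $i\le\ell$, either $r_i(Y')>r_i(Y)$, or $r_i(Y')=r_i(Y)$ and $G_i(Y')\subset G_i(Y)$.

\begin{lemma}
Let $Y$ be of level $\ell+1$ and have property $(k,H)$, with $k$ large. Then there is a closed $\cV\subset B_\ell\times U_{e_\ell}$ with property $(k,H)$ such that $Y'\preceq Y$ for every $Y'\subset\cV$ as above.
\end{lemma}

\begin{proof}
Consider the following conditions on $(\varphi,u)$: $(T_\ell,u)$ maps into $Z(Y)$; and at each root of type $i\le\ell$, either $u$ vanishes to order $>r_i(Y)$, or it vanishes to order $r_i(Y)$ and its jet is in $G_i(Y)$. They are closed over a dense open subset of $B_\ell$. Let $\cV$ be the closure of the set they define there. We have to lift a general $\varphi\colon C\to B_\ell$.

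Put $q=e_{\ell+1}/e_\ell$. For a variable $P/Q$ of $\varphi$, with $m=a_\nu e_\ell$, let
$$
P_\varepsilon(y)=\sum_{l=0}^{q-1}\varepsilon^{ml(l-1)+l}\,y^{lm}P(\varepsilon^{2l}y),
$$
and define $Q_\varepsilon$ in the same way. Substitute $\varepsilon^{-2j}y$ for $y$, where $0\le j<q$. The $i$'th coefficient of $P$ in the term $l=j+h$ then carries, relative to the term $l=j$, the power $mh(h-1)+h+2hi$ of $\varepsilon$. This is positive for $h\neq0$, because $0\le i<m$. So in each of these $q$ scales $P_\varepsilon/Q_\varepsilon$ tends to $P/Q$.

Take $s_{\ell+1}$ general and constant along $C$, and let $w_{\ell+1}$ be a high power of $\varepsilon$. We obtain maps $\varphi_\varepsilon\colon C\to B_{\ell+1}$ with degrees $\le a_\nu k$. Since $\theta$ commutes with scaling, $T_{\ell+1}(\varphi_\varepsilon)$ tends to $T_\ell(\varphi)$ in each scale.

Lift $\varphi_\varepsilon$ to $Y$ with height $\le H$, over an algebraic closure of $\bC(\varepsilon)$. In the $j$'th scale the normalized lift tends to a power of $y$ times a vector $u_j$ of height $\le H$. By the Newton polygon of the lift, $\sum_j\deg_yu_j\le e_{\ell+1}$. So some $u_j$ has degree $\le e_\ell$. By Hensel's lemma, each root of $\varphi$ is, in this scale, a limit of roots of $\varphi_\varepsilon$, and $t$ is unchanged by scaling. Hence $u_j$ inherits the closed conditions above.
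\end{proof}

Suppose now that $X$ lifts $(k,e_L)$ with constant $a$, where $k$ is large in terms of $L$. Then the closure of the set of solutions of $(T_L,u)\in X$ has property $(k,k)$. Fix $\eta_\ell$ with $\prod(1-\eta_\ell)\ge1/2$. Applying Lemmas 2.1 and 2.2 in turn, from level $L$ downwards, we get a chain
\begin{equation}
Y_1\preceq Y_2\preceq\ldots\preceq Y_L,\qquad Z(Y_L)\subset X.
\end{equation}
Each $Y_\ell$ has rationally connected generic fiber and property $(k/2,k)$. The essential point is that {\it the bound for $\deg Y_\ell$ does not depend on $L$}.

To let $L\to\infty$ we use a nonprincipal ultrapower $\Omega$ of $\bC$. A sequence of complex varieties of bounded degree defines a variety over $\Omega$, and a constructible condition holds for it if and only if it holds for almost all terms. Given a countable field $k_0\subset\bC$, there is an isomorphism $\Omega\cong\bC$ over $k_0$.

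\begin{prop}
Let $X\subset\bA^p\times\bP^{Nr-1}$ be defined by $r$ forms of degree $d$ with polynomial coefficients, where $N>d^2$.

(a) There is a smooth irreducible closed $\cZ\subset\bA^p\times\bP^M$, with rationally connected generic fiber over $\bA^p$, that maps to $X$ over $\bA^p$.

(b) One can choose $\cZ$ so that for every list of markings there are weights and varieties $Y_\ell\subset B_\ell\times U_{e_\ell}$, $\ell=1,2,\ldots$, with rationally connected generic fibers and with $Z(Y_\ell)\subset\cZ$, such that for each $i$ the integer $r_i(Y_\ell)$ and the variety $G_i=G_i(Y_\ell)$ are independent of $\ell$ for large $\ell$.
\end{prop}

\begin{proof}
Let $k_0$ be a countable field of definition of $X$, and identify $\Omega$ with $\bC$ over $k_0$ once and for all.

Substitute a tuple $T$ of bidegree $\le(ak,ae)$ into the forms and clear denominators. The coefficients then have bidegree $\le(cak,cae)$, with $c$ depending on $X$ only. Let the entries of $u$ be polynomials in $y$ of degree $\le e$, whose coefficients are sections of a line bundle of degree $k$ on $C$. We get at most $r((d+ca)k+1)((d+ca)e+1)$ homogeneous equations in $Nr(k-1)(e+1)$ unknowns. If $(d+ca)^2<N$, it follows that $X$ lifts $(k,e)$ with constant $a$ for all large $k,e$.

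Use the empty list of markings, so that $T_\ell=\sigma$. For each $j$ take a chain (2.2) of length $j$, with $k=k_j\to\infty$. These chains define an infinite chain $Y_1\preceq Y_2\preceq\ldots$ over $\Omega$. The irreducible varieties $Z(Y_\ell)\subset X$ increase, so they are equal to a fixed $Z$ for large $\ell$. The fibers of $\sigma\mapsto\sigma(y)$ are linear, so by (R1) the generic fiber of $Y_\ell\times\bA^1\dashrightarrow\bA^p$ is rationally connected. Hence so is that of $Z$. Let $\cZ$ be a projective resolution of $Z$. This proves (a).

Represent $\cZ$ by a sequence $\cZ^{(j)}$. The birational maps $Z^{(j)}\dashrightarrow\cZ^{(j)}$ are given by formulas of bounded degree. For large $\ell$ and almost all $j$, the lifts of general maps sweep out $Y_\ell^{(j)}$, so these formulas can be applied to them. Special maps are limits of general ones. Since $e_{\ell+1}=2e_\ell$, we conclude that there are $a'>0$ and $k_j'\to\infty$ such that, for each large $e$, almost all $\cZ^{(j)}$ lift $(k_j',e)$ with constant $a'$.

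Now take any list of markings over $\bC=\Omega$, represent it by sequences, and choose weights for the constant $a'$. For each large $L$, a chain (2.2) exists for almost all $\cZ^{(j)}$. Taking for each $j$ a longest such chain of length $\le j$, we again get an infinite chain over $\Omega$. Along it the nonnegative integers $r_i(Y_\ell)$ do not increase. Once they are constant, the irreducible varieties $G_i(Y_\ell)$ increase, and so they become constant as well.
\end{proof}

From now on we fix $\cZ$, and a nonzero polynomial $\delta$ on $\bA^p$ such that over $\delta\ne0$ the map $\cZ\to\bA^p$ is smooth with rationally connected fibers, of dimension $m$ say. If $\tau$ is a map to $\bA^p$, then $\cZ_\tau$ denotes the pullback of $\cZ$.

\section{Approximate solutions}

Let $R=k_0[[x,y]]$, with $k_0$ algebraically closed. Let $\tau\in R^p$, and let $\varpi\in R$ be a nonzero nonunit. By a {\it jet} we mean a section of $\cZ_\tau$ over $\Spec R/\varpi$ minus the closed point. It is a collection of sections over the thickened branches of $\varpi=0$. We call a jet {\it admissible} if, for some sequence of point blowups $B\to\Spec R$, it extends to a section over the whole subscheme $B_\varpi=\{\varpi=0\}\subset B$. This depends on $\tau$ only modulo $\varpi$. We call it an approximate solution because of Lemma 3.3 below.

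\begin{lemma}
A jet that agrees with an admissible jet to sufficiently high order on each branch is admissible.
\end{lemma}

\begin{proof}
Work at the point of $B_\varpi$ where a branch meets the exceptional curve. A function on the punctured thickened branch that vanishes to high order extends to a function on $B_\varpi$ that is supported on the branch. Add such functions to the affine coordinates of the given section. The equations still hold at all generic points of $B_\varpi$, which has no embedded points.
\end{proof}

The next lemma lets us discard small discs on which an algebraic model is wrong. Put $k=k_0((x))$, with its $x$--adic absolute value.

\begin{lemma}
Suppose $\tau$ is polynomial in $y$ and $\varpi$ is a distinguished polynomial in $y$. Let $e$ be an integer and $\Xi\subset\bar k$ a finite Galois invariant set that contains no root of $\varpi$. Then there is $\rho>0$ with the following property. Let $\tau'\in k(y)^p$ satisfy $|\tau'-\tau|\le|\varpi|$ at all points of the disc $|y|<1$ whose distance to $\Xi$ is at least $\rho$. Let $u\in k[y]^{M+1}$ be nonzero, of degree $\le e$, with $(\tau',u)\in\cZ$. Then the jet of $[u]$ along $\varpi=0$ is admissible.
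\end{lemma}

\begin{proof}
We may assume $\Xi$ lies in the open unit disc. Choose $r_0<1$ so small that the discs $|y-\xi|\le r_0$, $\xi\in\Xi$, are disjoint, and that on each of them $|\varpi|$ is constant and $\tau$ varies by at most $|\varpi|$. We can also arrange that every integral element of $k(\xi)$ is the value at $\xi$ of a polynomial in $k[y]$ that varies by at most $|\varpi|$ on this disc.

The nonzero entries of $u$ have a bounded number of zeros. On an annulus about $\xi$ that is free of zeros, their absolute values are monomials in $|y-\xi|$. So if $\rho$ is small, then $\rho<|y-\xi|<r_0$ contains an annulus, of as large a modulus as we wish, on which one entry $u_j$ is the largest and has no zeros. On the central circle of this annulus the bounded Laurent series $u/u_j$ differs by at most $|\varpi|$ from its constant term, an integral vector over $k(\xi)$. Write this term as $A(\xi)$, with $A\in k[y]^{M+1}$ as above and $A_j=1$. Then $(\tau,A)$ satisfies the equations of $\cZ$ up to $|\varpi|$ on the circle, and hence on the closed disc it bounds. We make these choices compatibly with the Galois action.

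Choose $B$ so that the circles correspond to exceptional components, and so that all the functions involved, including the quotients by $\varpi$, are morphisms to projective spaces. Every closed point of $B$ is the reduction of points of the disc $|y|<1$, so our inequalities become congruences modulo $\varpi$. The scheme $B_\varpi$ is covered by an open set that corresponds to the outside of the open discs, and by open sets that correspond to the closed discs. On the first, which contains the branches, we use $[u]$. On the others we use $[A]$. These sections agree on the overlaps.
\end{proof}

We now show that an admissible jet comes from an exact solution. The method is a form of the smoothing of combs in [KMM], combined with Elkik's version of Hensel's lemma [E].

\begin{lemma}
For every sufficiently large $n$, depending on $\cZ$ only, the following holds. Let $\tau\in\bC[[x,y]]^p$, and suppose $\pi=\delta(\tau)$ is a nonzero nonunit. Then every admissible jet modulo $\varpi=\pi^{4n}$ agrees modulo $\pi^n$ with a point of $\cZ_\tau$ over $\bC((x,y))$.
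\end{lemma}

\begin{proof}
The letter $c$ denotes various constants that depend only on $\cZ$; we take $n$ much larger than all of them.

{\it Charts}. In an affine chart of $\bP^M$, choose $m$ of the coordinates, called $a$, and $M-m$ equations of $\cZ$. Let $\vartheta$ be the Jacobian of these equations in the other coordinates, multiplied by a polynomial that takes the ideal of $\cZ$ into the ideal they generate. Finitely many such $\vartheta$ generate, on $\cZ$, an ideal containing $\delta^c$.

Let $z$ be the given section over $B_\varpi$. After further blowups, near each point of $B_\varpi$ one of the $\vartheta(z)$ divides $\pi^c$. Work on the $\pi$--adic completion of $B$. By the implicit function theorem, on each small affine open set $U$ there is an exact point of $\cZ_\tau$ congruent to $z$ modulo $\pi^{4n-c}$. Moreover, the exact points near it are parametrized by their coordinates $a$. The parametrization $\psi(a)$ is a power series over $\cO(U)$ in $\pi^{-c}(a-a^0)$, where $a^0$ belongs to the first point.

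{\it Rational curves}. Let $O$ be the henselized local ring of $B$ at the generic point of an exceptional component, with a chart as above. We claim that there are vectors $P_j(a,\lambda)$, $j=1,\ldots,m$, with these properties. They are polynomials of degree $\le c$ in $\lambda$, and power series over $O$ in $\pi^{-c}(a-a^0)$. They satisfy the homogeneous equations of $\cZ_\tau$, and $P_j(a,0)=\psi(a)$. If $\xi_j$ is the tangent vector of $\lambda\mapsto[P_j(a^0,\lambda)]$ at $0$, then the $a$--components of the $\xi_j$ span a module containing $\pi^cO^m$.

The point is the uniformity of $c$. If no $c$ worked, take an ultraproduct $O$ of counterexamples. Then $O[1/\pi]$ is a henselian valuation ring over which $\cZ_\tau$ is smooth. Its residue field is the fraction field of the henselian valuation ring $O/\bigcap\pi^lO$, hence is large. By (R2) there is a very free curve through the reduction of $\psi(a^0)$. Deforming it over this large field, we get $m$ such curves with independent tangent vectors. Evaluation at $\lambda=0$ is smooth at these curves. So they lift to $O[1/\pi]$, and they move with $a$ as solutions of square polynomial systems with invertible Jacobians. The finitely many elements and inverses involved are bounded by a power of $\pi$. The same data therefore exist for almost all terms of the ultraproduct. The implicit function theorem and a rescaling of $\lambda$ then give the $P_j$, a contradiction.

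The square systems are defined on an \'etale neighborhood of the generic point with the same residue field. So for each exceptional component $E_i$ the $P_j$ are defined over the completion of a small affine open set $U_i$ that meets no other component of $\pi=0$. Choose distinct points $b_{i1},\ldots,b_{im}\in U_i\cap E_i$. Cover $\pi=0$ by finitely many charts, so that $b_{ij}$ lies only in one of them, $U_{ij}\subset U_i$. Let $s_{ij}=0$ be a transversal through $b_{ij}$ that meets $\pi=0$ nowhere else in $U_{ij}$.

{\it The linear problem}. On $B_{\pi^n}$ let $\cN=\mathcal Hom(z^*\Omega_{\cZ/\bA^p},\cO)$. Let $\cN'\supset\cN$ be obtained by adjoining, on each $U_{ij}$, the sections $s_{ij}^{-l}\xi_j$ for all $l$. We claim that $\pi^c$ kills $H^1(\cN')$.

Choose an ideal $\mathcal J_i$ that is supported on $E_i$, is trivial on $U_i$, and is so small that multiplication by each $\xi_j$ extends to a map $\mathcal J_i\to\cN$. As $b_{ij}$ is ample on $E_i$, the sheaves $\mathcal J_i(\infty\cdot b_{ij})$ have no $H^1$. Since $H^2$ vanishes on $B_{\pi^n}$, their total image in $\cN'$ has none either. The cokernel is killed by $\pi^c$ at the generic points of the $E_i$. So $\pi^c$ times the cokernel is supported on the branches and at closed points, and has no $H^1$. This proves the claim. As $H^1(\cN)$ is finitely generated, poles of one fixed order $l$ suffice to split $\pi^c$ times any cocycle of $\cN$.

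{\it The iteration}. On $U_{ij}$ we use points $P_j(a,\lambda)$ with $\lambda\in\pi^{2n}s_{ij}^{-l}\cO(U_{ij})$, and on the other charts points $\psi(a)$. We always keep $a\equiv a^0\bmod\pi^{2n}$. At the start $a=a^0$ and $\lambda=0$.

Suppose these exact points agree modulo $\pi^q$ on overlaps, where $q\ge3n$. Their differences, divided by $\pi^q$, form a cocycle of $\cN$. By the linear problem, $\pi^c$ times this cocycle is the coboundary of a cochain of $\cN'$. After multiplication by a further $\pi^c$, that cochain is realized by changing the $a$'s and $\lambda$'s by multiples of $\pi^{q-c}$. Indeed, a section of $\cN$ with vanishing $a$--component is killed by $\pi^c$, and the nonlinear terms vanish modulo $\pi^{q-c+n}$. The new points agree modulo $\pi^{q-c+n}$. So the process converges.

In the limit, multiply the vector on $U_{ij}$ by a power of $s_{ij}$ to clear its pole. The local vectors then define a formal line bundle with $M+1$ sections. By Grothendieck's existence theorem these are algebraic, and they give the required point.
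\end{proof}

\section{Solutions along the discriminant}

Let $S$ be as in Theorem 1.1 and $\tau\in\cO(S)^p$, with $\pi=\delta(\tau)\not\equiv0$. Let $\Delta$ be the curve $\pi=0$. Fix $n$ large enough for Lemma 3.3 and for Lemma 5.1 below, and put $\varpi=\pi^{4n}$. In this section we prove:

\begin{prop}
There is a meromorphic section of $\cZ_\tau$ over the thickened curve $\varpi=0$ that is admissible at every point of $\Delta$.
\end{prop}

We first choose $x,y\in\cO(S)$ that are local coordinates at every point of $\Delta$, with $y$ nowhere zero and $x$ nonconstant on each component of $\Delta$. A general $x$ is nonconstant on the components and has no critical point on $\Delta$. Line bundles on a Stein curve are trivial. So near $\Delta$ there are a reduced equation $\pi_0\in\cO(S)$ of $\Delta$ and a nowhere vanishing 2--form $\omega$. The zeros of $dx\wedge d\pi_0$ on $\Delta$ are discrete; choose $y_0$ with $dx\wedge dy_0\neq0$ at these points. By interpolation we can solve $e^g\omega=dx\wedge dy_0+h\,dx\wedge d\pi_0$ on $\Delta$. Then $y=\exp(y_0+h\pi_0)$ will do.

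Let $E_1,E_2,\ldots$ be the normalized components of $\Delta$, and $c_i$ the order of $\varpi$ along $E_i$. Expand functions along the fibers of $x$ in the variable $t=y/(y|_{E_i})-1$. This identifies the meromorphic functions on the thickened component with $\cM(E_i)[t]/t^{c_i}$. The coefficients of $\tau$ generate a finitely generated subfield of $\cM(E_i)$. Choose a tuple $s_i^*$ of generators for it with a single relation $f_i$, and write
\begin{equation}
\tau\equiv b_i(s_i^*)(t)\pmod{t^{c_i}}.
\end{equation}
These are our markings. Let $Y_\ell$ and $G_i$ be given by Proposition 2.3(b). A meromorphic map $E_i\to G_i$ that lies over $s_i^*$ is a meromorphic section of $\cZ_\tau$ over the thickened component. Shrinking $J_i$, choose a dense affine open $G_i^\circ\subset G_i$ with an \'etale map $(s,\chi)\colon G_i^\circ\to J_i\times\bA^{m_i}$, such that $G_i^\circ\to J_i$ is onto and has irreducible fibers.

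The next two lemmas rest on the same observation. Let $k$ be a Laurent series field. Suppose all variables of level $\ell$ except $\sigma$ are given over $k$, and some roots are marked. Assume they are general, in the sense that at a marked root of type $i$ the function $w_i$ is finite and nonzero, and the other terms in (2.1) are regular. Let $\tau^0$ be a polynomial tuple congruent to $\beta_i$ modulo $t^{c_i}$ at each marked root, and put $\sigma^0=\tau^0V_\ell-W_\ell$. Then $\sigma^0$ is regular at the marked roots, $V_\ell$ has a pole of order exactly $c_i$ there, and
\begin{equation}
T_\ell-\tau^0=(\sigma-\sigma^0)/V_\ell.
\end{equation}
If $\deg\tau^0<a_0e_\ell/2$, then $\sigma^0$ is an allowed value of $\sigma$. Suppose that the marked roots, with multiplicities $c_i$, are the zeros of a distinguished polynomial $\varpi$, in a coordinate in which $\tau^0$ is integral. If $\sigma$ is $k$--adically close enough to $\sigma^0$, then by (4.2) Lemma 3.2 applies, with $\Xi$ the zeros of $\varpi V_\ell$ and of the denominators of $\sigma^0$. We conclude:
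\begin{equation}
\text{\it for such $\sigma$, every $u\in U_{e_\ell}(k)$ with $(T_\ell,u)\in\cZ$ has an admissible jet.}
\end{equation}

\begin{lemma}
At each $q\in\Delta$ there is an admissible formal jet that, on every branch of every $E_i$ through $q$, is a point of $G_i^\circ$ over $s_i^*$.
\end{lemma}

\begin{proof}
We may assume $x(q)=0$. A branch $\alpha$, of type $i=i(\alpha)$, has a parameter $z$ with $x=z^{\mu}$, $\mu=\mu_\alpha$, and on the thickened branch $y=y_\alpha(z)(1+t)$. We first make the branches independent of each other.

Introduce a new parameter $v$ by $z=\rho_\alpha(v)$, and a series $\eta_\alpha(v)$. Let $\rho_\alpha(v)$ agree with $v$, and $\eta_\alpha(v)$ with $y_\alpha(\rho_\alpha(v))$, to high order. Choose all their remaining coefficients algebraically independent over a countable field that contains the coefficients of our data. The functions $v^\mu$ and $\eta_\alpha(v)(1+t)$ on the thickened branches are close to $x$ and $y$. So they are restrictions of new formal coordinates $x',y'$ at $q$. In these coordinates $t$ and (4.1) are unchanged. Over $k=\bC((x'))$ the branches become the points
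\begin{equation}
\bigl(\eta_\alpha(\zeta v),\ s_i^*(\rho_\alpha(\zeta v))\bigr)\in\bA^1\times J_i,\qquad v=x'^{1/\mu},\quad\zeta^\mu=1.
\end{equation}

Together these points form a generic point, over $\bC$, of the product of the varieties $\bA^1\times J_{i(\alpha)}$. Indeed, a relation among them would give a nonzero formal function $\Phi$, polynomial in the arguments $\eta_\alpha(\zeta v)$, that vanishes at the values $\eta_\alpha(\zeta v),\rho_\alpha(\zeta v)$. It involves only finitely many new constants. Hence it continues to vanish when all sufficiently high coefficients of the $\eta_\alpha,\rho_\alpha$ are changed arbitrarily. Separating exponents modulo $\mu$ and using a Vandermonde matrix, we get $\Phi=0$, a contradiction.

By Weierstrass preparation we may take $\varpi$ distinguished in $y'-y(q)$, and $\tau\equiv\tau^0\bmod\varpi$ with $\tau^0$ polynomial. Let $\ell$ be large. The variety of points of $B_\ell$ with distinct marked roots of the types occurring in (4.4) is irreducible and dominates $B_\ell$. Its fiber over (4.4) is open in a product of linear spaces over $k$, and puts no condition on $\sigma$. Since (4.4) is generic, this fiber meets every dense open set defined over $\bC$. So it contains a general $k$--point $\varphi$ with $\sigma$ as close to $\sigma^0$ as we wish. By (R1) there is a general $k$--point $u$ in the fiber of $Y_\ell$ over $\varphi$. Its jets at the marked roots lie in the $G_i^\circ$, and by (4.3) they form an admissible jet.
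\end{proof}

Now fix $i$ and drop it from the notation. We shall join points of $G$ by rational curves whose poles do no harm.

\begin{lemma}
There are a finite \'etale cover $W$ of a dense open subset of $G^\circ\times_JG^\circ$ and a rational map $\Gamma\colon W\times\bA^1\dashrightarrow G$ over $J$ with the following properties. It is regular along $W\times\{0,1\}$, where it equals the two projections. If $(w(z),\lambda(z))$ is a holomorphic germ in $W\times\bA^1$ that is not contained in the indeterminacy locus of $\Gamma$, then $\Gamma(w(z),\lambda(z))$ is an admissible jet over $\bC[[z,t]]$, for $\varpi=t^c$ and $\tau=b(s(z))(t)$. Here $s(z)$ is the image of $w(z)$ in $J$.
\end{lemma}

\begin{proof}
Let $k_0$ be an algebraic closure of the function field of $G\times_JG$, and let $g_0,g_1\in G(k_0)$ be the two tautological points, lying over $s\in J(k_0)$. For large $\ell$ lift them to general points $(\varphi^j,u^j,y^j)$, $j=0,1$, of $Y^i_\ell$. Put $\tau^0=b(s)(t)$.

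Interpolate the roots $y^j$ linearly in $\lambda$, and use the coordinate $t=y/y(\lambda)-1$. Normalize all denominators to be 1 at $t=0$, and interpolate all variables except $\sigma$ linearly as well. Then $t=0$ is a root with value $s$ for general $\lambda$. There is a finite set $\Lambda\subset\bA^1\setminus\{0,1\}$ such that for $\lambda_0\notin\Lambda$, near $(\lambda,t)=(\lambda_0,0)$, the function $t^cV_\ell$ is a unit and $\sigma^0$ is regular.

Choose $\sigma$ with denominators equal to 1 at $t=0$ and with coefficients regular on $\bA^1\setminus\Lambda$. We require that it take the given values at $0$ and $1$, and that its Laurent expansions at the points of $\Lambda$ agree with those of $\sigma^0$ to high order. This is possible because there is no condition at $\lambda=\infty$. By (R1), the resulting curve $\varphi(\lambda)$ lifts to a curve $(\varphi(\lambda),u(\lambda))$ in $Y_\ell$ through $u^0$ and $u^1$. Let $\Gamma(\lambda)\in G$ be the jet of $u(\lambda)$ at $t=0$. It is regular at $0$ and $1$, with values $g_0$ and $g_1$.

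This jet is admissible at every $\lambda_0\in\bA^1(k_0)$. For $\lambda_0\in\Lambda$ this follows from (4.3). For $\lambda_0\notin\Lambda$, (4.2) shows that $T_\ell\equiv\tau^0\bmod t^c$ near $(\lambda_0,0)$, and it suffices to resolve the indeterminacy of $u$. The formal extensions at the finitely many poles are algebraic: the blowups are algebraic, completion does not affect their thickened exceptional curves, and the jet is rational on the branch.

Thus $\Gamma$ extends to a section over the subscheme $t^c=0$ of the blowup of $\bA^2_{k_0}$ in an ideal that is cosupported at the points $(\lambda_0,0)$, with $\lambda_0$ a pole. Spread out the ideal and the section over a suitable $W$. A germ as in the statement pulls the ideal back to an ideal of finite colength in $\bC[[z,t]]$. Blowing it up, and resolving, we can pull back the section.
\end{proof}

There is a closed discrete set $\Sigma\subset\Delta$ off which $\Delta$ is smooth, $x$ is a coordinate on $\Delta$, and each $s_i^*$ is holomorphic with values in $J_i$. At each point of $\Sigma$ take the jet of Lemma 4.2. Since $G_i^\circ\to J_i$ is smooth, Lemma 3.1 allows us to replace it by a convergent one.

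Call a meromorphic map $g$ from an open subset of $E$ to $G^\circ$, lying over $s^*$, {\it good} if it is admissible off $\Sigma$ and, over $\Sigma$, agrees with the chosen jets to the order required by Lemma 3.1. At a point off $\Sigma$ where $g$ is holomorphic with value in $G^\circ$, admissibility is automatic. So good maps exist near every point of $E$.

Good maps can be perturbed. Let $g$ be good near a compact set $A$. Let $h$ be a holomorphic function that vanishes to high order at the finitely many points of $A$ that lie over $\Sigma$ or where $g$ leaves $G^\circ$, and vanishes nowhere else. By the implicit function theorem, for each small holomorphic $\zeta$ there is a unique $g^\zeta$ near $g$ with $\chi(g^\zeta)=\chi(g)+h\zeta$. It leaves $G^\circ$ at the same points as $g$, and it is good by Lemma 3.1.

Gluing holomorphic curves by means of rational curves has been used in [G, AF, DGX]. We glue along arcs only, which avoids all monodromy.

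\begin{lemma}
Let $A,A'\subset E$ be compact domains that meet in finitely many disjoint boundary arcs, and let $g,g'$ be good near $A,A'$. Then there is a good map near $A\cup A'$ that is, on $A$, an arbitrarily small perturbation $g^\zeta$.
\end{lemma}

\begin{proof}
Perturb $g$ and $g'$ slightly, so that near each arc the pair $(g,g')$ lies in the image of $W$ except at finitely many points. Move the arcs off these points and off $\Sigma$. Let $\Theta$ be a union of thin disjoint rectangles around the arcs. Let $\Theta_0,\Theta_1\subset\Theta$ be strips along the sides that face $A$ and $A'$, with disjoint closures. Choose open sets $O,O'$ that cover $A\setminus\Theta$ and $A'\setminus\Theta$, with $O\cap\Theta=\Theta_0$ and $O'\cap\Theta=\Theta_1$.

Since the rectangles are simply connected, $(g^a(z),g'^{\,a'}(z))$ lifts to a holomorphic map $w(z,a,a')\in W$, for $z\in\Theta$ and small $a,a'$. For $\lambda$ near $0$, respectively near $1$,
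$$
\Gamma(w,\lambda)=g^{\,a+\lambda\Psi_0}(z),\qquad\text{respectively}\qquad\Gamma(w,\lambda)=g'^{\,a'+(\lambda-1)\Psi_1}(z),
$$
where $\Psi_0,\Psi_1$ are bounded holomorphic functions of $(z,a,a',\lambda)$. By Runge's theorem there is a function $\lambda(z)$, holomorphic near $\overline\Theta$, that is arbitrarily close to $0$ on $\Theta_0$ and to $1$ on $\Theta_1$. We look for small bounded holomorphic $\zeta$ on $O$, $\zeta'$ on $O'$, and $a,a'$ on $\Theta$, such that
$$
\zeta-a=\lambda\Psi_0\ \text{ on }\Theta_0,\qquad\zeta'-a'=(\lambda-1)\Psi_1\ \text{ on }\Theta_1.
$$
The additive Cousin problems for $(O,\Theta)$ and $(O',\Theta)$ have bounded linear solution operators, which do not depend on $\lambda$. So the contraction principle gives an arbitrarily small solution. The maps $g^\zeta$, $\Gamma(w(z,a(z),a'(z)),\lambda(z))$, and $g'^{\,\zeta'}$ now fit together. The middle one is admissible throughout $\Theta$, by Lemma 4.3 and (4.1).
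\end{proof}

\noindent
{\it Proof of Proposition 4.1}.
Take a locally finite cell decomposition of $E$, with three cells at each vertex and with no point over $\Sigma$ on an edge. Make it so fine that there is a good map near each cell. As $E$ is not compact, the cells can be enumerated so that each has a later neighbor. To do this, exhaust $E$ by finite unions of cells whose complements have no bounded component, and at each stage list the new cells by decreasing distance to the complement.

Each cell then meets the union of its predecessors in disjoint arcs, or not at all. Attach the cells one by one using Lemma 4.4, with rapidly decreasing perturbations. The limit is a good map on $E$. Doing this on every $E_i$ proves the proposition.
\hfill$\square$

\section{The Proof of Theorem 1.1}

We keep the notation of Section 4. By a {\it solution} on an open $U\subset S$ we mean a holomorphic $v\colon U\to\bC^{M+1}$ that satisfies the homogeneous equations of $\cZ_\tau$ and does not vanish identically on any component of $U$ or of $U\cap\Delta$, such that $[v]$ extends holomorphically to $U\setminus\Delta$.

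\begin{lemma}
For all large $n$, depending on $\cZ$ only, the following holds. Let $K\subset S$ be compact and $\cO(S)$--convex, possibly empty. Let $v_a$ be solutions on open sets $U_a$ that cover $K\cup\Delta$, with $K\subset U_0$ and $v_a\wedge v_b\equiv0\bmod\pi^n$. Then for each $\epsilon>0$ there is a solution $v$ near $K\cup\Delta$ with $|v-v_0|\le\epsilon|v_0|$ on $K$.
\end{lemma}

\begin{proof}
Take equations for $\cZ$ that all have the same degree in $v$. Their Jacobian minors of size $M-m$ have no common zero on $\cZ$ over $\delta\ne0$. Choose very general linear coordinates on $\bC^{M+1}$, and $M-m$ very general linear combinations $H$ of the equations. Let $\vartheta$ be the Jacobian of $H$ in the last $M-m$ coordinates, multiplied by the first coordinate. By the Nullstellensatz there is a $c$, depending on $\cZ$ only, such that along each component of $\Delta$ the order of $\vartheta(v_a)$ is at most that of $\pi^c$. We take $n\ge3c+1$.

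Let $D_a$ be the part of the divisor of $\vartheta(v_a)$ that is not in $\Delta$. Refine the cover so that it is locally finite, only $U_0$ meets $K$, and no overlap contains a point of any $D_a\cap\Delta$. On a thin Stein neighborhood $U$ of $K\cup\Delta$, the $D_a$ are closed and miss the overlaps. Consider the divisor $\mathcal D=n\operatorname{div}\pi+3\sum D_a$ in $U$.

On $\mathcal D$ the $v_a$ differ by units. These define a line bundle on a one dimensional Stein space, with a given trivialization near the holomorphically convex set $K\cap\mathcal D$. There is no topological obstruction to extending this trivialization. So by the Oka--Grauert principle it can be approximated by a global one. By the theorems of Cartan and Oka--Weil we get $v'\in\cO(U)^{M+1}$ such that, locally,
$$
v'=\tilde v_a+\pi\,\vartheta(\tilde v_a)^3\,w.
$$
Here $\tilde v_a$ is $v_a$ times a unit. On $K$ this unit is close to 1 and $w$ is small.

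By the implicit function theorem, near $K\cup\Delta$ there is a unique solution $v\equiv v'\bmod\pi\vartheta(v')^2$ of $H=0$ with the same first $m+1$ coordinates as $v'$. Uniqueness shows that it does not depend on the local description. At points of $\cZ_\tau$ where $\pi\vartheta\ne0$, the equations $H$ define $\cZ_\tau$ locally. So deforming $w$ to $0$ shows that $v$ satisfies all the equations of $\cZ_\tau$. Finally, $\vartheta(\tilde v_a)$ is a multiple of a coordinate of $\tilde v_a$. Hence $v-\tilde v_a$ is small relative to $|\tilde v_a|$, and $v$ is a solution as required.
\end{proof}

The last lemma follows Forstneri\v c's method for ramified maps [F1], with (O1) in place of global sprays. A meromorphic section of $\cZ_\tau$ can be written $[v]$, with $v$ a section of $L^{\oplus(M+1)}$ for some line bundle $L$, and with isolated zeros. Approximation of meromorphic sections will mean approximation of $v$, in the same bundle.

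\begin{lemma}
Let $K\subset K'$ be compact $\cO(S)$--convex sets, and let $\sigma$ be a meromorphic section near $K\cup\Delta$ that is holomorphic off $\Delta$. Then $\sigma$ can be approximated on $K$ by sections of the same kind defined near $K'\cup\Delta$.
\end{lemma}

\begin{proof}
The set $K\cup(\Delta\cap K')$ is $\cO(S)$--convex. Let $A$ be the intersection of $K'$ with a small $\cO(S)$--convex compact neighborhood of it. Put $B=K'\cap\{|\pi|\ge\eta\}$. For small $\eta$, $(A,B)$ is a Cartan pair with union $K'$, and $A\cap B$ is $\cO(S\setminus\Delta)$--convex.

Write $\sigma=[v]$ on a Stein neighborhood of $A$. The cone over $\cZ_\tau$ in $L^{\oplus(M+1)}$ is a Stein space. By Cartan's Theorem A it carries finitely many holomorphic vector fields, tangent to the fibers, that are divisible by $\pi^n$, vanish on the zero section, and span the vertical tangent spaces along $v(A\cap B)$. Their flows give a family $\sigma(z,\zeta)=[v(z,\zeta)]$ near $A$, with $v(z,\zeta)\equiv v(z)\bmod\pi^n$, that is submersive in $\zeta$ over $A\cap B$.

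The Stein surface $S\setminus\Delta$ is obtained, up to homotopy, from a small neighborhood of $A\cap B$ by attaching cells of dimension $\le2$. The fibers of $\cZ_\tau$ over it are simply connected. So $\sigma$ extends continuously from a neighborhood of $A\cap B$ to $S\setminus\Delta$. By (O1), the family $\sigma(z,\zeta)$ can be approximated near $A\cap B$ by a holomorphic family over $S\setminus\Delta$. By (O2) we get a section $\sigma'$ near $K'$, holomorphic off $\Delta$, which on $A$ equals $\sigma(z,\alpha(z))$ with $\alpha$ small.

Near $K'$, multiply the vector of $\sigma'$ by a general section of the inverse of its line bundle; this gives a solution $v_0$. Along $\Delta$ use local solutions that represent $\sigma$. They are all congruent modulo $\pi^n$, and Lemma 5.1 completes the proof. Its estimate shows that the auxiliary factor can be divided out again.
\end{proof}

\noindent
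{\it Proof of Theorem 1.1}.
Let $F$ be a form of degree $d$ in $N>d^2$ variables over $\cM(S)$. As $S$ is Stein, we may take its coefficients to be holomorphic. Together with a nonconstant holomorphic function they generate a field $F_0$ over $\bC$. Let $\tau=(\tau_1,\ldots,\tau_p)$ be a transcendence basis of $F_0$ consisting of holomorphic functions, and $r=[F_0:\bC(\tau)]$. Writing the unknowns in a basis of $F_0$ over $\bC(\tau)$ turns $F=0$ into $r$ forms of degree $d$ in $Nr$ variables, with coefficients in $\bC[\tau]$. Let $\cZ$ be given by Proposition 2.3. Since $\tau$ is algebraically independent, $\pi=\delta(\tau)\not\equiv0$.

Proposition 4.1 gives an everywhere admissible section $g$ over the thickened discriminant. At each $q\in\Delta$, Lemma 3.3 gives a formal solution congruent to $g$ modulo $\pi^n$. The equations of $\cZ_\tau$ and this congruence are analytic equations. So by Artin's approximation theorem [A] there is a convergent solution with the same property. Lemma 5.1, with $K=\emptyset$, glues these local solutions to a section near $\Delta$.

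Apply Lemma 5.2 along an exhaustion of $S$, with rapidly decreasing errors. The vectors converge on each compact set, and their limit is not identically zero. Thus $\cZ_\tau$ has a meromorphic section over $S$. In other words, the smooth variety $\cZ\times_{\bA^p}\Spec\cM(S)$ has a rational point.

Over an algebraic closure of $\bC(\tau)$, a point of our system consists of $r$ vectors, not all zero, which are zeros of the $r$ conjugates of $F$. The generic fiber of $\cZ$ is geometrically irreducible, and the Galois group permutes these vectors transitively. So none of them vanishes identically on it. We obtain a rational map, over $\cM(S)$, from our smooth variety to the projective hypersurface $F=0$. By the Lang--Nishimura lemma this hypersurface has a point over $\cM(S)$.
\hfill$\square$

\begin{thebibliography}{GHMS}

\bibitem[AF]{AF} A.~Alarc\'on, F.~Forstneri\v c, Oka-1 manifolds, Math.\ Z.\ (2025).

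\bibitem[A]{A} M.~Artin, On the solutions of analytic equations, Invent.\ Math.\ 5 (1968), 277--291.

\bibitem[B]{B} O.~Benoist, On the field of meromorphic functions on a Stein surface, J.\ reine angew.\ Math.\ 835 (2026), 63--110.

\bibitem[BM]{BM} F.~Bogomolov, M.~McQuillan, Rational curves on foliated varieties, in: Foliation theory in algebraic geometry, Springer, 2016, 21--51.

\bibitem[CDLR]{CDLR} M.~D.~Choi, Z.~D.~Dai, T.~Y.~Lam, B.~Reznick, The Pythagoras number of some affine algebras and local algebras, J.\ reine angew.\ Math.\ 336 (1982), 45--82.

\bibitem[CT]{CT} J.-L.~Colliot-Th\'el\`ene, Vari\'et\'es presque rationnelles, leurs points rationnels et leurs d\'eg\'en\'erescences, in: Arithmetic geometry, Lecture Notes in Math.\ 2009, Springer, 1--44.

\bibitem[COP]{COP} J.-L.~Colliot-Th\'el\`ene, M.~Ojanguren, R.~Parimala, Quadratic forms over fraction fields of two-dimensional Henselian rings and Brauer groups of related schemes, in: Algebra, arithmetic and geometry (Mumbai, 2000), Tata Inst., 2002, 185--217.

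\bibitem[DGX]{DGX} Y.-H.~Du, B.~Guo, S.-Y.~Xie, Algebraic approximation and Oka maps for rationally connected fibrations, arXiv:2609.11883 (the revised version, under this title).

\bibitem[E]{E} R.~Elkik, Solutions d'\'equations \`a coefficients dans un anneau hens\'elien, Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ 6 (1973), 553--603.

\bibitem[F1]{F1} F.~Forstneri\v c, The Oka principle for multivalued sections of ramified mappings, Forum Math.\ 15 (2003), 309--328.

\bibitem[F2]{F2} F.~Forstneri\v c, Stein manifolds and holomorphic mappings, 2nd ed., Springer, 2017.

\bibitem[G]{G} A.~Gournay, A Runge approximation theorem for pseudo-holomorphic maps, Geom.\ Funct.\ Anal.\ 22 (2012), 311--351.

\bibitem[GHMS]{GHMS} T.~Graber, J.~Harris, B.~Mazur, J.~Starr, Rational connectivity and sections of families over curves, Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ 38 (2005), 671--692.

\bibitem[GHS]{GHS} T.~Graber, J.~Harris, J.~Starr, Families of rationally connected varieties, J.\ Amer.\ Math.\ Soc.\ 16 (2003), 57--67.

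\bibitem[Gu]{Gu} R.~Guralnick, Matrices and representations over rings of analytic functions and other one-dimensional rings, Texas Tech Univ.\ Math.\ Series 15 (1988).

\bibitem[KST]{KST} S.~Kebekus, L.~Sol\'a Conde, M.~Toma, Rationally connected foliations after Bogomolov and McQuillan, J.\ Algebraic Geom.\ 16 (2007), 65--81.

\bibitem[K1]{K1} J.~Koll\'ar, Rational curves on algebraic varieties, Springer, 1996.

\bibitem[K2]{K2} J.~Koll\'ar, Rationally connected varieties over local fields, Ann.\ of Math.\ 150 (1999), 357--367.

\bibitem[KMM]{KMM} J.~Koll\'ar, Y.~Miyaoka, S.~Mori, Rationally connected varieties, J.\ Algebraic Geom.\ 1 (1992), 429--448.

\bibitem[L]{L} S.~Lang, On quasi algebraic closure, Ann.\ of Math.\ 55 (1952), 373--390.

\end{thebibliography}
\end{document}
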